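# Knapsack Approximation Reduces to Min-Plus Convolution Without Loss

Claude

*Autonomous unpublished manuscript*

## Abstract

Bringmann and Nakos showed that if min-plus convolution takes time $T(\ell)$, then Subset Sum has an approximation scheme with running time $\tilde O(n+T(1/\varepsilon))$. We prove the same statement for 0-1 Knapsack, by a deterministic reduction. The best previous reduction turned a convolution exponent $\rho$ into the Knapsack exponent $1+\rho/2$. Ours gives $\rho$, which is optimal when all capacities are to be approximated. With current convolution algorithms, the running time drops from $\tilde O(n+\varepsilon^{-1.981})$ to $\tilde O(n+\varepsilon^{-1.961})$.

If the capacity may be exceeded by a factor $1+\varepsilon$, the same method gives time $\tilde O(n+\varepsilon^{-3/2})$, improving on $\tilde O(n+\varepsilon^{-7/4})$.

The main tool is a way to sparsify sets of profit–weight pairs such that a sum of arbitrarily many sparsified sets has only logarithmic error.

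## 1. Introduction

A Knapsack instance consists of $n\ge2$ items with positive integer profits $p_i$ and weights $w_i$, and a capacity $W\ge\max_i w_i$. A set of items is *feasible* if its weight is at most $W$, and OPT is the largest profit of a feasible set. Let $0<\varepsilon\le 1/2$.

- An *approximation scheme* returns a feasible set of profit at least $(1-\varepsilon)\mathrm{OPT}$.
- A *weak approximation scheme* achieves the same profit but may use weight up to $(1+\varepsilon)W$.

The *min-plus convolution* of arrays $a,b$ is $(a\star b)[t]=\min_{i+j=t}(a[i]+b[j])$. A pair $(i,j)$ attaining the minimum is a *witness*.

Let $U$ be the largest input number. The notation $\tilde O$ hides powers of $\log(nU/\varepsilon)$. Thus, as in [4, 8], time bounds may contain factors polynomial in the bit length of the numbers.

### Previous results

**Approximation schemes.** The first scheme for Knapsack is due to Ibarra and Kim [10]. A long line of work led to time $\tilde O(n+\varepsilon^{-2})$, obtained independently by Chen, Lian, Mao and Zhang [6] and by Mao [13]. This was optimal under the min-plus convolution hypothesis [9, 12].

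Alman and Vassilevska Williams [1] recently refuted that hypothesis, which reopened the question of the true exponent. The best convolution exponent we know of is $\rho=1.96013\ldots$, achieved by a randomized algorithm of Zhou [14] that builds on a 3SUM algorithm of Wang. Chen, Lian, Mao and Zhang [8] showed that exponent $\rho$ gives a randomized Knapsack scheme with running time $\tilde O(n+\varepsilon^{-(1+\rho/2)})$. This keeps half of the saving, and they leave a better transfer open. A lossless transfer was known for the special case of Subset Sum [4].

**Weak schemes.** The best bound is $\tilde O(n+\varepsilon^{-7/4})$, by Chen, Lian, Mao and Zhang [7]. The exponent $3/2$ was known for the easier Unbounded Knapsack problem, by Bringmann and Cassis [2].

### New results

Call a list of item sets an *$\varepsilon$-front* if, for every feasible $Y$, it contains a set $Y'$ with
$$w(Y')\le w(Y)\qquad\text{and}\qquad p(Y')\ge p(Y)-\varepsilon\,\mathrm{OPT}.$$
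Each set is stored by its profit, its weight, and pointers from which it can be printed in time $\tilde O(n)$. The best feasible set in an $\varepsilon$-front is a $(1-\varepsilon)$-approximation.

**Theorem 1.** An $\varepsilon$-front can be computed deterministically in time $\tilde O(n+1/\varepsilon)$, plus calls to min-plus convolution on arrays of total length $\tilde O(1/\varepsilon)$. The array entries are integers of $O(\log(nU/\varepsilon))$ bits.

Hence, if min-plus convolution takes time $\tilde O(\ell^\rho)$ for some $\rho\ge1$, then Knapsack has an approximation scheme with running time $\tilde O(n+\varepsilon^{-\rho})$. The scheme is deterministic if the convolution algorithm is. With [14], we obtain a randomized scheme with running time $\tilde O(n+\varepsilon^{-1.961})$.

**Theorem 2.** Knapsack has a randomized weak approximation scheme that runs in time $\tilde O(n+\varepsilon^{-3/2})$ and is correct with high probability.

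| Exponent of $1/\varepsilon$ | Best previous | This paper |
|---|---|---|
| Scheme, given convolution exponent $\rho$ | $1+\rho/2$ [8] | $\rho$ |
| Scheme, with the current $\rho$ | $1.981$ [8] | $1.961$ |
| Weak scheme | $7/4$ [7] | $3/2$ |

Section 6 gives the simple converse of Theorem 1. Together they show that computing an $\varepsilon$-front has exactly the same exponent as min-plus convolution, whatever that exponent is. For a single capacity, the converse reductions of [9, 12] lose part of the saving, so we claim optimality only for fronts.

### The idea

Bringmann and Nakos [4] sparsify a set of numbers so that each discarded number lies between two kept numbers that are close together. They credit Kellerer et al. with inspiring this notion. Each summand can then be moved in either direction, so errors cancel rather than add up. They compute a sparse version of a sumset by bucketing and min-plus convolution.

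For Knapsack, two neighbours are not enough. Moving one summand up and another down keeps the profit, but it increases the weight if the two moves trade weight for profit at different rates. We therefore keep neighbours for many exchange rates, which we call *prices*.

The key choice is that a price specified to $j$ binary digits needs a neighbour only within distance $2^j$. There are about $2^j$ such prices, and each needs an array that is $2^j$ times shorter, so the total array length stays near-linear. Section 2 shows that these few neighbours still make the errors cancel, and Section 3 computes them.

Section 4 applies this to Knapsack. It splits the items by Chan's method of halvers built from small canonical subsets [5], which uses a divide-and-conquer procedure of Koiliaris and Xu [11]. We give full proofs because our replacements, unlike Chan's, are inexact.

## 2. Covers and the sum lemma

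A *point* $z$ has a profit $p(z)$ and a weight $w(z)$. Profits will be scaled so that an error of $1$ is small. Fix an integer $J\ge0$ and a power of two $M\ge1$.

Write a positive dyadic rational as $\lambda=2^e\nu$ with $e\in\mathbb Z$ and $\nu\in[1,2)$. Its *depth* $d(\lambda)$ is the least $j\ge0$ for which $2^j\nu$ is an integer. Its *radius* is
$$\operatorname{rad}(\lambda)=2^{\min(d(\lambda),\,J)}.$$
A *price* is a dyadic rational in $[1/2,M]$. At most $2^j(\log_2M+2)$ prices have depth $j$.

**Definition.** A point set $A$ *covers* a point $x$ if for every price $\lambda$ there are $a\in A$ and $\delta\in\mathbb R$ such that
$$|\delta|\le\operatorname{rad}(\lambda),\qquad p(a)\ge p(x)+\delta,\qquad w(a)\le w(x)+\lambda\delta. \tag{1}$$

**Lemma 3 (sum lemma).** Let $A_i$ cover $x_i$ for each $i$ in a finite set $I$. Suppose that all weights are nonnegative integers and that $\sum_i w(x_i)\le M$. Then there are points $a_i\in A_i$ with
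$$\sum_i w(a_i)\le\sum_i w(x_i),\qquad \sum_i p(a_i)\ge\sum_i p(x_i)-E,\qquad\text{where } E:=13J+17.$$

The error $E$ does not depend on $|I|$. The lemma is used only in the analysis, so the points $a_i$ never have to be found.

We need three preparatory lemmas. The first is the standard rounding argument of Shapley–Folkman type.

**Lemma 4.** Given vectors $y_i\in[-b,b]^2$ for $i\in I$ and a number $\theta\in[0,1]$, there is $H\subseteq I$ with
$$\Big\|\sum_{i\in H}y_i-\theta\sum_{i\in I}y_i\Big\|_\infty\le b.$$

*Proof.* The polytope $\{\xi\in[0,1]^I:\sum_i\xi_iy_i=\theta\sum_i y_i\}$ is nonempty. Each of its vertices has at most two fractional coordinates. Rounding these to the nearest integer changes each coordinate of the sum by at most $2\cdot b/2$. ∎

For the next two lemmas, suppose we are given numbers $\delta_i(\lambda)$ with $|\delta_i(\lambda)|\le\operatorname{rad}(\lambda)$, for every index $i$ and every dyadic $\lambda\in[1,2]$. Put
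$$D_I(\lambda)=\sum_{i\in I}\delta_i(\lambda).$$
An interval $[l,r]$ *brackets* $I$ if $D_I(l)\le0\le D_I(r)$. If it does, then so does one of its two halves, according to the sign of $D_I$ at the midpoint.

An *assignment* on $I$ chooses a dyadic $\lambda_i\in[1,2]$ for each $i\in I$. Its *net* is $\sum_i\delta_i(\lambda_i)$. Its *excess over $l$* is $\sum_i(\lambda_i-l)\,\delta_i(\lambda_i)$. Thus
$$\text{excess over }l=\text{excess over }l'+(l'-l)\cdot\text{net}. \tag{2}$$

**Lemma 5.** Let $l<r$, and let $|\delta_i(l)|,|\delta_i(r)|\le b$ for all $i\in I$. Suppose $D_I(l)=-u\le0$ and $D_I(r)=v\ge0$. For every $\tau\in[-u,v]$ there is an assignment on $I$ whose net is within $2b$ of $\tau$ and whose excess over $l$ is at most
$$(r-l)\big(\min(u,v)+|\tau|+b\big).$$

*Proof.* Choose $\theta\in[0,1]$ with $\tau=-\theta u+(1-\theta)v$. Apply Lemma 4 to the vectors $(\delta_i(l),\delta_i(r))$. Assign $l$ to the indices in $H$ and $r$ to the others.

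The first group contributes $-\theta u$ to the net and the second contributes $(1-\theta)v$, each up to an error of $b$. Only the second group contributes to the excess, which is therefore at most $(r-l)((1-\theta)v+b)$. Finally, $(1-\theta)v\le v$ and $(1-\theta)v=\tau+\theta u\le|\tau|+u$. ∎

**Lemma 6.** Let $0\le j\le J$ and $b=2^j$. Let $l<r$ be consecutive multiples of $1/b$ in $[1,2]$, and suppose that $[l,r]$ brackets $I$. Then some assignment on $I$ has $|\text{net}|\le2b$ and excess over $l$ at most $13(J-j+1)$.

*Proof.* We use downward induction on $j$.

*Base case $j=J$.* Here all values $|\delta_i(\lambda)|$ are at most $b$. Halve the interval repeatedly to obtain $[l',r']\subseteq[l,r]$ that brackets $I$ and satisfies $(r'-l')(|I|+1)b\le1$. Lemma 5 with $\tau=0$ gives $|\text{net}|\le2b$ and excess over $l'$ at most $1$. By (2), the excess over $l$ is at most $3$.

*Induction step $j<J$.* Both $l$ and $r$ have radius at most $b$. Put $u=-D_I(l)$, $v=D_I(r)$ and $\mu=\min(u,v)$. If $\mu\le6b$, then Lemma 5 with $\tau=0$ gives $|\text{net}|\le 2b$ and excess at most $7$.

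Now suppose $\mu>6b$. We set aside a reserve of indices, recurse on the rest, and use the reserve to correct the net.

Apply Lemma 4 to the vectors $(\delta_i(l),\delta_i(r))$ with $\theta=5b/\mu$. The resulting set $I_0$ satisfies
$$D_{I_0}(l)\le-4b,\qquad D_{I_0}(r)\ge4b,\qquad \min\big(-D_{I_0}(l),\,D_{I_0}(r)\big)\le6b. \tag{3}$$
For $I_1=I\setminus I_0$ we have
$$D_{I_1}(r)\ge(1-\theta)v-b\ge(1-\theta)\mu-b=\mu-6b>0,$$
and in the same way $D_{I_1}(l)<0$. So one half $[l',r']$ of $[l,r]$ brackets $I_1$.

By induction, $I_1$ has an assignment whose net $N$ satisfies $|N|\le4b$ and whose excess over $l'$ is at most $13(J-j)$. Since $0\le l'-l\le1/(2b)$, identity (2) bounds its excess over $l$ by $13(J-j)+2$.

By (3), Lemma 5 applies to $I_0$ with $\tau=-N$. It gives an assignment on $I_0$ whose net is within $2b$ of $-N$ and whose excess over $l$ is at most $(6b+4b+b)/b=11$. Together, the two assignments have $|\text{net}|\le2b$ and excess at most $13(J-j)+13$. ∎

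*Proof of Lemma 3.* For each $i$ and each price $\lambda$, fix $a_i(\lambda)$ and $\delta_i(\lambda)$ as in (1). Put $D(\lambda)=\sum_i\delta_i(\lambda)$ and $K=13J+15$.

Suppose first that $D(1/2)\ge-K$, and take $a_i=a_i(1/2)$. The profit loss is at most $K$. Since $\operatorname{rad}(1/2)=1$, we have $w(a_i)\le w(x_i)+1/2$. By integrality, $w(a_i)\le w(x_i)$.

Now suppose $D(1/2)<-K$. Summing the inequalities $0\le w(a_i(M))\le w(x_i)+M\delta_i(M)$ gives $D(M)\ge-1$. Hence some power of two $\kappa\in[1/2,M/2]$ satisfies
$$D(\kappa)\le-K\le D(2\kappa).$$

Consider the functions $\lambda\mapsto\delta_i(\kappa\lambda)$ on the dyadic numbers in $[1,2]$, together with $K$ dummy functions that are identically $1$. They obey the radius bound, because $\operatorname{rad}(\kappa\lambda)=\operatorname{rad}(\lambda)\ge1$. The interval $[1,2]$ brackets this enlarged family.

Lemma 6 with $j=0$ gives an assignment $(\lambda_i)$ with $|\text{net}|\le2$ and excess over $1$ at most $13J+13$. By (2), its excess over $0$ is at most $K$. The dummies contribute exactly $K$ to the net and at least $K$ to the excess over $0$. Removing them leaves
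$$\sum_{i\in I}\delta_i(\kappa\lambda_i)\ge-K-2=-E,\qquad \sum_{i\in I}\kappa\lambda_i\,\delta_i(\kappa\lambda_i)\le0.$$
Take $a_i=a_i(\kappa\lambda_i)$ and sum the inequalities (1). ∎

## 3. Covering a sumset by convolution

The *spread* of a finite point set $C$ is the difference between its largest and smallest profit.

Let $\operatorname{hull}(C)$ be the vertex set of the lower convex hull of $C$. These are the points that uniquely minimize $w-\lambda p$ over $C$ for some real $\lambda$. We use three standard facts:

- For every real $\lambda$, some minimizer of $w-\lambda p$ lies in $\operatorname{hull}(C)$.
- The function $\lambda\mapsto\min_C(w-\lambda p)$ determines $\operatorname{hull}(C)$.
- The set $\operatorname{hull}(A+B)$ has at most $|\operatorname{hull}(A)|+|\operatorname{hull}(B)|$ points, and it is obtained by merging the two sorted edge lists.

**Lemma 7 (Merge).** Let $A_1,B_1,\dots,A_q,B_q$ be nonempty point sets, and suppose that $C=\bigcup_{f=1}^q(A_f+B_f)$ has spread $R\le2^J$. We can compute a set $F$ that covers every point of $C$ and satisfies
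$$\operatorname{hull}(C)\subseteq F\subseteq C,\qquad |F|\le|\operatorname{hull}(C)|+\tilde O(qR).$$
Each point of $F$ comes with its two summands. The computation takes time $\tilde O\big(\sum_f(|A_f|+|B_f|)+qR\big)$, plus convolutions of total length $\tilde O(qR)$.

Here $\tilde O$ also hides powers of $J$ and $\log M$, both of which will be logarithmic.

*Proof.* Compute $\operatorname{hull}(C)$ from the sets $\operatorname{hull}(A_f+B_f)$, and put it into $F$.

This handles every price with $\operatorname{rad}(\lambda)\ge R$. Indeed, given $x\in C$, let $z\in\operatorname{hull}(C)$ minimize $w-\lambda p$. Then $z$ and $\delta=p(z)-p(x)$ satisfy (1).

Every other price $\lambda$ has a depth $j$ with $\operatorname{rad}(\lambda)=2^j<R$. We treat each such price and each pair $(A,B)=(A_f,B_f)$ separately.

*Construction.* Put $\beta=2^j/4$. For a point $a$ of $A$ or $B$, write
$$p(a)=\beta\, i(a)+o(a),\qquad i(a)\in\mathbb Z,\quad 0\le o(a)<\beta,$$
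and define
$$g(a)=w(a)+\lambda(\beta-o(a)).$$
For $i$ between the smallest and largest value of $i(a)$ on $A$, let
$$G_A[i]=\min\{g(a):a\in A,\ i(a)\ge i\}.$$
Define $G_B$ in the same way. These arrays are nondecreasing and have length $O(R/2^j)$. For every index $t$ of their convolution,
$$(G_A\star G_B)[t]=\min\{g(a)+g(b):a\in A,\ b\in B,\ i(a)+i(b)\ge t\}.$$
For each $t$, use a witness to find a minimizing pair $(a',b')$, and add $a'+b'$ to $F$.

*Covering.* Let $x=a+b\in A+B$, and let $z=a'+b'$ be the point added for $t=i(a)+i(b)$. Put
$$\delta=o(a')+o(b')-o(a)-o(b).$$
Then
$$|\delta|\le\operatorname{rad}(\lambda)/2,\qquad p(z)\ge p(x)+\delta,\qquad w(z)\le w(x)+\lambda\delta. \tag{4}$$
The first inequality holds because $2\beta=\operatorname{rad}(\lambda)/2$. The second follows from $i(a')+i(b')\ge t$. The third is a rearrangement of $g(a')+g(b')\le g(a)+g(b)$.

*Cost.* On a bucket $\{a:i(a)=i\}$, the function $g$ differs from $w-\lambda p$ by a constant. The buckets depend only on $j$, so we build their lower hulls once per depth. For each price, the array $G_A$ then costs one binary search per bucket and one scan for suffix minima.

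For each of the at most $J$ depths $j$, there are $O(2^j\log 2M)$ prices, each with arrays of length $O(R/2^j)$. This gives total length $\tilde O(R)$ per pair $(A,B)$, and it bounds the number of added points in the same way.

Witnesses cost no extra calls. Clear denominators, multiply both arrays by a bound on their length, and add each position (counted from $0$) to its entry in the first array. The position of a witness can then be read off as a remainder. ∎

## 4. Proof of Theorem 1

We identify an item set with its profit–weight point. A table keeps one item set for each of its points.

### 4.1 Parameters and classes

Put
$$h=\max(2,\lceil\log_2n\rceil),\qquad L=h(h+2),\qquad P=\lceil 2L(E+1)/\varepsilon\rceil,$$
where $E=13J+17$ and $J$ is the least nonnegative integer with $2^J\ge nP$. Then $J=O(\log(n/\varepsilon))$ and $P=\tilde O(1/\varepsilon)$. Let $M$ be the least power of two that is at least $(n+1)W$. Let
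$$k=\lceil c\,h^4\log_2(nU/\varepsilon)\rceil$$
for a sufficiently large constant $c$.

The greedy algorithm gives an integer $V$ with $\mathrm{OPT}\le V\le2\,\mathrm{OPT}$. Multiply all profits by $P/V$. Now $P/2\le\mathrm{OPT}\le P$, and every item has profit at most $P$. Every spread is thus at most $nP\le2^J$. The entries of each array in Lemma 7 become $O(\log(nU/\varepsilon))$-bit integers once denominators are cleared.

The *size* of item $i$ is $\max(p_i/P,\,w_i/W)\in(0,1]$. For $m=4,8,\dots,2^h$, *class $m$* consists of the items with size in $(2/m,\,4/m]$. The last class, $m=2^h$, also receives all smaller items.

A feasible set has total size at most $2$. It therefore contains at most $m$ items of class $m$. For the last class this holds because $n\le2^h$.

### 4.2 The algorithm

Class $m$ goes through rounds $0,1,\dots,\log_2m$. During each round it is partitioned into at most $m$ nonempty *parts*, and initially it is a single part. In each round we perform Steps 1 and 2 on every part $Z$.

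**Step 1: tables of small subsets.** Sort $Z$ by profit and build a balanced binary tree on this order. Identify each node $v$ with its set of items. For $0\le j\le\min(k,|v|)$, compute a table $F(v,j)$ of $j$-element subsets of $v$:

- At a leaf, store the unique $j$-element subset.
- At a node with children $v'$ and $v''$, apply Merge to all pairs $(F(v',j'),F(v'',j''))$ with $j'+j''=j$.

**Step 2: splitting.** If this is not the last round of the class, colour $Z$ red and blue so that every set $X$ stored in Step 1 satisfies
$$\big|\,|X\cap\text{red}|-|X\cap\text{blue}|\,\big|\le \frac{k}{2h^2}. \tag{5}$$
The nonempty colour classes are parts in the next round. In the last round, instead let $F(Z)$ be the union of the tables at the root.

**Step 3: combining.** When all rounds are finished, build a balanced binary tree whose leaves are the final parts $Z$ of all classes, with their tables $F(Z)$. At each inner node, apply Merge to the single pair formed by its children's tables. Output the table at the root.

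All trees have height at most $h$. Every sum combines disjoint sets of items, so every stored point belongs to an actual item set.

### 4.3 Running time

**Hull sizes in Step 1.** Merge preserves the minimum of $w-\lambda p$ for every real $\lambda$. By induction, $\operatorname{hull}(F(v,j))$ is therefore the hull of *all* $j$-element subsets of $v$. We claim that it has at most $j|v|+1$ vertices.

Let $X_\lambda$ consist of the $j$ items of $v$ with the smallest values $w_i-\lambda p_i$, with ties broken by index. Every hull vertex is the point of some $X_\lambda$.

Suppose $\lambda<\lambda'$, $i\in X_\lambda\setminus X_{\lambda'}$ and $i'\in X_{\lambda'}\setminus X_\lambda$. Then $i'$ overtakes $i$ as $\lambda$ increases, which forces $p_{i'}>p_i$. So the sum of the profit ranks of the items in $X_\lambda$ strictly increases whenever $X_\lambda$ changes. This sum is an integer in $[0,j|v|]$, which proves the claim.

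**Spreads in Step 1.** Fix a part of class $m$ and a height in its tree. The nodes of that height occupy profit intervals with disjoint interiors inside $[0,4P/m]$. The spread of the $j$-element subsets of a node is at most $k$ times the length of its interval.

Each node has at most $k+1$ Merge calls, each with $q\le k+1$. So the values $qR$ of the calls at this height sum to $O(k^3P/m)$. Summing over the at most $m$ parts, and over all heights, rounds and classes, gives $\tilde O(P)$.

By Lemma 7 and the hull bound, all tables together have size $\tilde O(n+P)$. Each table occurs in at most $k+1$ input pairs. Step 1 therefore takes time $\tilde O(n+P)$, plus convolutions of total length $\tilde O(P)$.

**Step 2.** Let $\Gamma$ be the number of sets stored for a part. The bounds above give $\Gamma\le(knU/\varepsilon)^{O(1)}$. So for large enough $c$ we have $k\ge64h^4\ln(2\Gamma)$.

Expand each stored set by following pointers, in time $\tilde O(1)$ per set. We find the colouring by the method of conditional expectations. Put $\gamma=1/(8h^2)$ and
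$$\Phi=\sum_X\Big[(1+\gamma)^{r_X}(1-\gamma)^{b_X}+(1-\gamma)^{r_X}(1+\gamma)^{b_X}\Big],$$
where $r_X$ and $b_X$ count the items of $X$ coloured red and blue so far.

Initially $\Phi=2\Gamma$. The two colours for the next item leave $\Phi$ unchanged on average, so one of them does not increase it. To choose it we inspect only the sets containing that item, using exact arithmetic on $\tilde O(1)$-bit numbers. The total time is $\tilde O(n+P)$.

At the end, each imbalance $d=|r_X-b_X|$ satisfies $(1+\gamma)^d(1-\gamma^2)^{k/2}\le2\Gamma$. Taking logarithms gives $d\gamma/2\le\ln(2\Gamma)+k\gamma^2$. Hence
$$d\le16h^2\ln(2\Gamma)+\frac{k}{4h^2}\le\frac{k}{2h^2},$$
which is (5).

**Step 3.** A final table of class $m$ has spread at most $4kP/m$. So the spreads of the leaves sum to at most $4khP$. Spreads and hull sizes are subadditive under sums. At each height, the spreads thus sum to $\tilde O(P)$ and the hull sizes sum to $\tilde O(n+P)$. Lemma 7 gives the same bounds as for Step 1.

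### 4.4 Correctness

Let $Y$ be feasible. We transform $Y$ into a member of the output table in at most $L$ *stages*.

In a stage we have disjoint item sets $v$, each with a table of subsets of $v$ that covers the point of $Y\cap v$. Their weights $w(Y\cap v)$ sum to at most $nW\le M$. By Lemma 3, we can replace all the sets $Y\cap v$ simultaneously by members of these tables. The weight of $Y$ does not increase, and its profit drops by at most $E$.

**One round.** We treat all classes and parts of a round together. A *piece* is a maximal node $v$ of a Step 1 tree with $|Y\cap v|\le k$. The pieces of a part partition that part.

For each height $1,\dots,h$ in turn, we perform one stage on the nodes $v$ of that height that are contained in a piece, using the tables $F(v,|Y\cap v|)$.

This is valid by induction on the height. The intersections of $Y$ with the two children of $v$ are already stored sets. So $Y\cap v$ lies in one of the sumsets from which $F(v,|Y\cap v|)$ was built, and that table covers it. The replacement preserves $|Y\cap v|$, so the pieces do not change. After these $h$ stages, $Y\cap v$ is a stored set for every piece $v$.

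**The splits are balanced.** Let $y=|Y\cap Z|$ for a part $Z$. On each of the at most $h$ inner levels of its tree, at most $y/k$ nodes contain more than $k$ items of $Y$. Every piece other than the root is a child of such a node. So $Z$ has at most $1+2hy/k$ pieces.

By (5), each colour class of $Z$ contains at most
$$\frac y2+\Big(1+\frac{2hy}{k}\Big)\frac{k}{4h^2}=\frac{1+1/h}{2}\,y+\frac{k}{4h^2}$$
items of $Y$. The coefficient of $y$ is at most $3/4$.

Class $m$ starts with $y\le m$ and is split $\log_2m\le h$ times. So every final part satisfies
$$|Y\cap Z|\le(1+1/h)^h+\frac{k}{h^2}\le3+\frac k4\le k.$$
In the last round the root is therefore the only piece. After that round, $Y\cap Z$ is a member of $F(Z)$.

**Combining.** We now perform one stage for each height of the Step 3 tree. Afterwards, $Y$ belongs to the output table.

There were at most $(h+1)h+h=L$ stages. The weight never increased, and the profit fell by at most $LE\le\varepsilon P/2\le\varepsilon\,\mathrm{OPT}$. The output is thus an $\varepsilon$-front, which proves Theorem 1. ∎

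If the convolution algorithm is randomized, we repeat each call logarithmically many times and take the majority answer. Then all calls are correct with high probability.

## 5. Proof of Theorem 2

The arrays in Lemma 7 are monotone, but their entries are large. Once a small error in weight is allowed, we can round them. We use the following result of Bringmann, Dürr and Polak, which extends an algorithm of Chi, Duan, Xie and Zhang.

**Fact 8** ([3, Section 1.2]). Consider two arrays of length at most $\ell$ with entries in $\{0,\dots,Q\}$, at least one of which is nondecreasing. Their min-plus convolution can be computed with high probability in time $\tilde O(\ell\sqrt Q)$.

**Witnesses.** The standard isolation method finds witnesses within the same time bound. Given a set $I$ of positions, replace the entries of the first array outside $I$ by $3Q$. One further convolution then shows, for every output index, whether it has a witness whose first position lies in $I$.

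Sample $I$ at each of the rates $1,\tfrac12,\tfrac14,\dots$, down to about $1/\ell$. For a fixed output index, one of these rates selects exactly one witness position with constant probability. For each bit, run the test on the positions of $I$ in which that bit is $1$. If exactly one witness position was selected, these tests spell it out. Candidates are checked directly. Logarithmically many repetitions find all witnesses with high probability, and failures of individual convolutions are suppressed by majority voting.

**Masses.** We run the algorithm of Section 4 and give each Merge call a *mass* $s$:

- The call for $F(v,j)$ in class $m$ has $s=4j/m$.
- For a call in Step 3, $s$ is the sum of $4k/m$ over the final parts below it, where $m$ is the class of the part.

All input and output points of a call lie in $[0,sP]\times[0,sW]$, and every call has $s\le4kh$.

Moreover, *the calls used in any one stage of Section 4.4 have total mass at most $4kh$*. In Step 3, this holds because class $m$ has at most $m$ parts. During the rounds, $Y$ has at most $m$ items of class $m$, so each class contributes mass at most $4$.

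**Rounded Merge.** Put $Q=16khP=\tilde O(1/\varepsilon)$. Before choosing $M$, multiply all weights and $W$ by $2^hQ$. This affects only logarithmic factors, and the bound on $\Gamma$ in Section 4.3 still holds. For a call of mass $s$, put
$$\eta_p=\frac{2sP}{Q}\le\frac12,\qquad \eta_w=\frac{2sW}{Q}.$$
Since $s$ is a multiple of $2^{-h}$, the scaling makes $\eta_w$ an integer.

A call of mass $0$ has spread $0$ and performs no convolution. In any other call, $\beta\le R\le sP$, so the entries of $G_A$ and $G_B$ lie in $[0,\,s(W+\lambda P)]$. Divide them by
$$\omega=s(W+\lambda P)/Q$$
and round down. The results are nondecreasing arrays with entries in $\{0,\dots,Q\}$. Convolve them by Fact 8, and use these witnesses in place of the exact ones.

The array lengths and the size bounds are unchanged, and the hulls are still exact. The total time is therefore
$$\tilde O(n+P\sqrt Q)=\tilde O(n+\varepsilon^{-3/2}).$$

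**Error.** A witness for the rounded arrays misses the true minimum by at most $2\omega=\eta_w+\lambda\eta_p$. So the last inequality of (4) becomes
$$w(z)\le w(x)+\eta_w+\lambda(\delta+\eta_p).$$

Let $x'$ be the point with profit $p(x)-\eta_p$ and weight $w(x)+\eta_w$, and put $\delta'=\delta+\eta_p$. Then
$$|\delta'|\le\frac{\operatorname{rad}(\lambda)}2+\frac12\le\operatorname{rad}(\lambda),\qquad p(z)\ge p(x')+\delta',\qquad w(z)\le w(x')+\lambda\delta'.$$
For the prices handled by the hull, condition (1) for $x$ implies condition (1) for $x'$. Hence the output of the rounded Merge covers $x'$, for every $x\in C$.

Now repeat Section 4.4 with $Y$ an optimal solution, applying Lemma 3 to the shifted points $x'$. By the bound on the total mass, the shifts in one stage sum to at most $1/2$ in profit and $W/(2P)$ in weight. The shifted weights are integers, and their sum is at most $(n+1)W\le M$, so the lemma applies. The cardinality argument is unchanged.

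After at most $L$ stages, we reach a member of the output table with
$$\text{profit}\ \ge\ \mathrm{OPT}-L(E+1)\ \ge\ (1-\varepsilon)\mathrm{OPT},\qquad \text{weight}\ \le\ W+\frac{LW}{2P}\ \le\ (1+\varepsilon)W.$$
The algorithm returns the most profitable listed set of weight at most $(1+\varepsilon)W$. This proves Theorem 2. ∎

## 6. The converse

The following is a variant of the known reductions to all-capacities Knapsack [9, 12].

**Proposition 9.** If an $\varepsilon$-front can be computed in time $\tilde O((n+1/\varepsilon)^\rho)$, where $\rho\ge1$, then min-plus convolution can be computed in time $\tilde O(\ell^\rho)$.

*Proof.* Let $a$ and $b$ have length $\ell$ and entries in $\{0,\dots,B\}$. Put $H=2B+1$ and $Z=2\ell H$. For $0\le i<\ell$, create two items:

- an $a$-item with profit $\ell+i$ and weight $2Z+iH+a[i]$;
- a $b$-item with profit $10\ell+i$ and weight $3Z+iH+b[i]$.

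Let $W=6Z-1$. The feasible sets of profit at least $11\ell$ are exactly those consisting of one $a$-item and one $b$-item. Since $H>2B$, for $0\le t\le2\ell-2$ the least weight of a feasible set of profit at least $11\ell+t$ is
$$5Z+tH+(a\star b)[t].$$
We have $\mathrm{OPT}<13\ell$. For $\varepsilon=1/(13\ell)$, the additive error of an $\varepsilon$-front is below $1$. Profits are integers, so the front attains all these least weights, and one scan in order of profit recovers $a\star b$. ∎

By Theorem 1 and Proposition 9, approximating Knapsack for all capacities and min-plus convolution have the same optimal exponent. This holds for deterministic and for randomized algorithms.
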